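\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand\E{\mathbb{E}}
\newcommand\R{\mathbb{R}}
\newcommand\Z{\mathbb{Z}}
\newcommand\cE{\mathcal{E}}
\newcommand\cF{\mathcal{F}}
\newcommand\cL{\mathcal{L}}
\newcommand\cM{\mathcal{M}}
\newcommand\cP{\mathcal{P}}
\newcommand\eps{\varepsilon}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\supp}{supp}
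\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Stationary measures on manifolds]{Stationary probability measures on manifolds: the conservative case}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 37H15; Secondary 37C40, 60J05, 28A80}
\keywords{Random walks, stationary measures, random diffeomorphisms, measure rigidity, tangent measures}

\begin{abstract}
The stationary probability measures of random matrix products on projective spaces have been classified without any algebraic assumption. We take up the classification problem for non-linear random walks. Consider a random walk by volume-preserving $C^{1+\theta}$ diffeomorphisms of a closed manifold of any dimension, which expands on average the tangent planes of every intermediate dimension. We prove that each of its ergodic stationary measures is either the volume or is carried by a finite orbit, and that every infinite orbit equidistributes. Zero Lyapunov exponents are allowed, and no gap or pinching condition is imposed. For an arbitrary $C^1$ random walk with finite first moment, we show that an ergodic stationary measure is invariant unless volume is contracted along an invariant subbundle. Both results come from a semisimplicity theorem for the tangent measures of a stationary measure.
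\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a closed connected Riemannian manifold of dimension $d$ and $\mu$ a Borel probability measure on $\Diff^1(M)$. If $f_1,f_2,\ldots$ are drawn independently with law $\mu$, the points $x_n=f_n\circ\cdots\circ f_1(x_0)$ form a Markov chain on $M$. This paper is about the classification of the probability measures preserved by this chain, which are called \emph{$\mu$-stationary}.

We begin with some background. The problem is well understood in two algebraic situations. The first is that of linear maps acting on a projective space. The works of Furstenberg \cite{Fu}, Furstenberg--Kifer \cite{FK}, Guivarc'h--Raugi \cite{GR} and Benoist--Quint \cite{BQproj} were completed by Aoun--Sert \cite{AS1,AS2}, who described all stationary measures under a first moment assumption. Their last step is a rigidity theorem: in the critical case, the action on the span of a stationary measure is semisimple. The second situation is that of Zariski-dense walks on tori and on finite-volume quotients of simple Lie groups. There, by Bourgain--Furman--Lindenstrauss--Mozes \cite{BFLM} and Benoist--Quint \cite{BQ1}, the only non-atomic stationary probability measure is the Haar measure.

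A central question is how much of this rigidity survives when the maps are not algebraic. On surfaces it was answered by Brown--Rodriguez Hertz \cite{BRH}; see also Chung \cite{Ch}. In higher dimension, Brown--Eskin--Filip--Rodriguez Hertz \cite{BEFR} treat finitely supported walks by $C^\infty$ diffeomorphisms. Under expansion hypotheses they classify the stationary measures which have no zero Lyapunov exponent. This restriction bears on the unknown measure, and it already fails for the walks on quotients of simple Lie groups. B\'enard--Zhang \cite{BZ} obtain a classification for $C^2$ walks which are volume-preserving or nearly so, under gap and pinching conditions on the derivatives.

We prove the classification for volume-preserving walks in every dimension, with expansion on average as the only dynamical hypothesis (Theorem \ref{thm.main}). This hypothesis is a condition on the stationary measures of the projective action of the derivative. The proof rests on a statement in the spirit of \cite{AS2}, valid for every walk with finite first moment: on the directions in which a stationary measure is fractal at small scales, the derivative splits as a non-random direct sum of blocks, each with a single exponent (Theorem \ref{thm.key}). This also yields a general criterion for a stationary measure to be invariant (Theorem \ref{thm.inv}).

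\bigskip

Here are the precise statements. Let $\Gamma_\mu$ be the semigroup generated by the support of $\mu$ and $\mu^n$ the law of $f_n\circ\cdots\circ f_1$. For a subspace $W$ of $T_xM$, let $\Jac(D_xf|W)$ be the factor by which $D_xf$ multiplies the volume of $W$; it is $1$ if $W=\{0\}$. Put $\Lip(f)=\max\{\|Df\|_\infty,\|Df^{-1}\|_\infty\}$. We say that $\mu$ has \emph{finite first moment} if $\log\Lip$ is $\mu$-integrable. Such a measure is \emph{uniformly expanding} if for some $N\geq1$,
\begin{equation}\label{eq.UE}
\int\log\Jac(D_xf|W)\,d\mu^N(f)>0\qquad\text{for all $x\in M$ and all }\{0\}\neq W\subsetneq T_xM .
\end{equation}
By compactness the left side is then bounded away from $0$, and the condition does not depend on the metric. The walk acts on the bundle $\Gr(TM)$ of tangent subspaces of all dimensions, and a stationary probability measure $\eta$ on this bundle has a \emph{cocycle average}
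$$\alpha(\eta)=\iint\log\Jac(D_xf|W)\,d\mu(f)\,d\eta(x,W).$$
Under \eqref{eq.UE}, $\alpha(\eta)>0$ whenever $\eta$ is carried by proper non-zero subspaces. We write $m$ for the Riemannian volume, normalized to have mass one.

\begin{theorem}[Classification]\label{thm.main}
Let $d\geq2$ and $0<\theta\leq1$. Let $\mu$ be a uniformly expanding probability measure whose support consists of $m$-preserving diffeomorphisms which, together with their inverses, are uniformly bounded in $C^{1+\theta}$. Then every ergodic $\mu$-stationary probability measure on $M$ is either $m$ or the uniform measure on a finite $\Gamma_\mu$-orbit.
\end{theorem}

Expansion of lines and hyperplanes alone would not be enough: the diagonal action of $\SL_2(\Z)$ on $\mathbb T^2\times\mathbb T^2$ expands both, and it preserves subtori. As in the homogeneous setting, the classification determines the behaviour of every orbit.

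\begin{corollary}\label{cor.orbits}
Under the assumptions of Theorem \ref{thm.main}, there are at most countably many finite $\Gamma_\mu$-orbits. If the orbit of $x_0$ is infinite, then almost surely $\frac1n\sum_{k<n}\delta_{x_k}\to m$. In particular every orbit is finite or dense.
\end{corollary}

Since \eqref{eq.UE} is an open condition, the theorem of Benoist--Quint on compact spaces persists under conservative non-linear perturbations.

\begin{corollary}\label{cor.perturb}
Let $G$ be a connected non-compact simple Lie group, $\Lambda$ a cocompact lattice, and $g_1,\ldots,g_p$ elements of $G$ whose images generate a Zariski-dense subgroup of $\Ad G$. Let $h_1,\ldots,h_p$ be $C^{1+\theta}$ diffeomorphisms of $G/\Lambda$ which preserve the Haar measure. If each $h_i$ is sufficiently $C^1$-close to $g_i$, then the conclusions of Theorem \ref{thm.main} and Corollary \ref{cor.orbits} hold for $\mu=\frac1p\sum\delta_{h_i}$.
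\end{corollary}

\begin{proof}
It suffices to check \eqref{eq.UE} when $h_i=g_i$. The derivative is then a random matrix product in the adjoint representation $\mathfrak g$. For $0<k<d$, a decomposable unit vector of $\wedge^k\mathfrak g$ is not $G$-fixed, so its component in the sum of the non-trivial irreducible subrepresentations has norm bounded below. In each of these the walk is strongly irreducible, unbounded and unimodular. By Furstenberg's theorem \cite{Fu}, $\frac1n\int\log|gv|\,d\mu^n(g)$ converges there to a positive limit, uniformly over unit vectors $v$.
\end{proof}

Our second result requires neither expansion nor an invariant volume. The \emph{Furstenberg entropy} of a stationary measure $\nu$ is
$$h_\mu(\nu)=\iint\log\frac{df_*\nu}{d\nu}\,df_*\nu\,d\mu(f),$$
the inner integral being $+\infty$ if $f_*\nu\not\ll\nu$. It is non-negative, and it vanishes exactly when $\nu$ is $\Gamma_\mu$-invariant. An \emph{invariant subbundle} is a measurable field of subspaces $F(x)\subset T_xM$ with $D_xf\,F(x)=F(fx)$ for $\mu\otimes\nu$-almost every $(f,x)$. It defines a stationary lift of $\nu$ to $\Gr(TM)$, whose cocycle average we denote by $\alpha(F)$. This is the sum of the Lyapunov exponents of $F$.

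\begin{theorem}[Invariance principle]\label{thm.inv}
Let $\mu$ be a probability measure on $\Diff^1(M)$ with finite first moment and $\nu$ an ergodic $\mu$-stationary probability measure. There is an invariant subbundle $F$ such that
$$h_\mu(\nu)\leq-\alpha(F).$$
In particular, if $\alpha(F)\geq0$ for every invariant subbundle, then $\nu$ is $\Gamma_\mu$-invariant.
\end{theorem}

The classical invariance principle of Ledrappier \cite{Le}, Crauel \cite{Cr} and Avila--Viana \cite{AV} says that a non-invariant stationary measure has a negative exponent; see \cite{BRH2} for a recent entropy formula in this direction. The contracted directions usually depend on the future of the walk. Theorem \ref{thm.inv} finds contraction along a subbundle which does not. For area-preserving $C^2$ maps of surfaces, its last assertion is the stiffness theorem of \cite{BRH}.

We do not classify the stationary measures of dissipative walks, so the dissipative results of \cite{BRH,BEFR,BZ} are not covered. The recent preprint \cite{AC}, which we have not been able to consult, concerns the absolute continuity of measures that are already invariant and may overlap with that part of Theorem \ref{thm.main}.

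\subsection{Outline of the proof}

In \S\ref{sec.red} we reduce Theorem \ref{thm.main} to showing that a non-atomic stationary measure is invariant and has full dimension. Passing from large dimension to the volume by a spectral argument is the scheme of \cite{BFLM,BH,BZ}. The spectral estimate is due to DeWitt--Dolgopyat \cite{DD}, and ergodicity of the volume under expansion hypotheses is the subject of DeWitt--Dolgopyat--Zhang \cite{DDZ}. We include proofs of both in the regularity we need.

The main work is in \S\ref{sec.tangent}. We magnify $\nu$ around a typical point $x$ and average over scales, which gives a random measure $\sigma$ on $T_xM$. This construction and its invariance under a change of base point are due to M\"orters--Preiss \cite{MP} and Hochman \cite{Ho1}, and Hochman \cite{Ho2} used it to prove rigidity in dimension one. The walk acts linearly on $\sigma$. To each Euclidean structure $P$ on $T_xM$ we attach the entropy $\Psi(P)$ of $\sigma$ observed through a Gaussian noise of shape $P$. The first two derivatives of such a function are known in information theory \cite{GSV,PP}. Our main observation is that scale invariance turns the Hessian into the mean square of a commutator, so that $\Psi$ is \emph{geodesically convex} (Proposition \ref{prop.convex}).

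By the ergodic theorem, $\Psi$ has the same slope at both ends of the geodesic followed by the derivative cocycle. It is therefore affine there, and this forces $\sigma$ to be a product along the Oseledets splitting. This is an infinitesimal analogue of the product structure of Barreira--Pesin--Schmeling \cite{BPS}. Now the splitting is random, whereas $\sigma$ has essentially only countably many product decompositions (Lemma \ref{lem.count}). The latter fact is akin to the Darmois--Skitovich theorem, and was suggested by Wu's theorem on exceptional projections \cite{Wu}. Theorem \ref{thm.key} follows.

In \S\ref{sec.last} we deduce that, under uniform expansion, $\nu$ is invariant and $\sigma$ is a Dirac mass or the Lebesgue measure. We then use long words of the walk to show that the Lebesgue behaviour spreads from fine scales to coarse ones. This gives full dimension.

\section{Preliminary reduction}\label{sec.red}

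In this section the assumptions of Theorem \ref{thm.main} are in force. We show that Theorem \ref{thm.main} is a consequence of the following statement.

\begin{theorem}\label{thm.inter}
Every ergodic $\mu$-stationary probability measure $\nu$ is $\Gamma_\mu$-invariant. If $\nu$ has no atom, then $\log\nu(B(x,r))/\log r\to d$ in $\nu$-probability as $r\to0$.
\end{theorem}

From \eqref{eq.UE}, a Taylor expansion of the exponential and the Markov property, we get $s\in(0,\frac12)$, $c_1>0$ and $\varrho<1$ such that
\begin{equation}\label{eq.moment}
\int\Jac(D_xf|W)^{-2s}\,d\mu^n(f)\leq c_1\varrho^n\qquad(n\geq0,\ \{0\}\neq W\subsetneq T_xM).
\end{equation}
Write $A^{-\mathsf T}$ for the inverse transpose of $A$. When $|\det A|=1$ we have $|A^{-\mathsf T}\xi|=\Jac(A|\xi^\perp)\,|\xi|$, so \eqref{eq.moment} also applies to covectors.

Let $H^r$ be the Sobolev spaces of $M$, with norms $\|\cdot\|_r$ defined through the Laplacian. The operator $\cL\phi=\int\phi\circ f^{-1}d\mu(f)$ is a contraction of $L^2=H^0$ and is bounded on $H^r$ for $|r|\leq1$. Let $k$ be one of the kernels
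$$k(r)=r^{-d-2s},\qquad\text{or}\qquad k(r)=\min\{r^{-d-1},Rr^{-d-2s}\}\ \text{ with }R\geq1 .$$
For $\tau\geq1$ they satisfy $\tau^{d+2s}k(r)\leq k(r/\tau)\leq\tau^{d+1}k(r)$, and $\int_{\R^d}\min\{1,|z|^2\}k(|z|)\,dz$ is bounded independently of $R$. Set
$$\cE(\psi)=\iint|\psi(x)-\psi(y)|^2k(\dist(x,y))\,dm\,dm,\qquad a(\xi)=\int_{\R^d}|e^{i\langle\xi,z\rangle}-1|^2k(|z|)\,dz .$$
The function $a$ is radial and $a(\tau\xi)\geq\tau^{2s}a(\xi)$ for $\tau\geq1$. For the first kernel, $a$ is a multiple of $|\xi|^{2s}$ and $\cE(\psi)+\|\psi\|_0^2$ is comparable to $\|\psi\|_s^2$.

Fix $n$. In this section $C_0$ denotes constants independent of $n$ and $R$, and $C$ denotes constants which may depend on $n$ but not on $R$. Cover $M$ by balls $B_j=B(y_j,\delta)$ such that the balls $2B_j$ have multiplicity at most $C_0$. Choose smooth $\chi_j$ supported in $B_j$ with $\sum\chi_j^2=1$, and identify $2B_j$ with a ball of $\R^d$ by normal coordinates. We take $\delta$ so small that on $2B_j$ distance and volume are comparable to the Euclidean ones with constant $C_0$, and
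$$\dist(fx,fy)\leq2|A_j(x-y)|\qquad(x,y\in2B_j,\ f\in\supp\mu^n),\quad\text{where }A_j=D_{y_j}f .$$

\begin{lemma}\label{lem.local}
For $\psi_j\in L^2(\R^d)$, $\psi\in L^2(M)$ and $f\in\supp\mu^n$,
\begin{align}
\cE\Big(\sum_j\chi_j\psi_j\Big)&\leq C_0\sum_j\int a(\xi)|\widehat{\psi_j}|^2d\xi+C\sum_j\|\psi_j\|_0^2,\label{eq.loc1}\\
\sum_j\int a(A_j^{-\mathsf T}\xi)|\widehat{\chi_j\psi}|^2d\xi&\leq C_0\,\cE(\psi\circ f^{-1})+C\|\psi\|_0^2.\label{eq.loc2}
\end{align}
\end{lemma}

\begin{proof}
If $|\det A|=1$, Plancherel's formula gives
$$\int a(A^{-\mathsf T}\xi)|\widehat\phi|^2d\xi=\iint|\phi(x)-\phi(y)|^2k(|A(x-y)|)\,dx\,dy.$$
Thus both left sides are double integrals. Pairs at distance at least $\delta$ are absorbed by the $L^2$ terms. Any other pair involves at most $C_0$ indices $j$, and lies in $2B_j\times2B_j$ for each of them. For such a pair use
$$|\chi_j\phi(x)-\chi_j\phi(y)|^2\leq2|\phi(x)-\phi(y)|^2+C|x-y|^2|\phi(y)|^2 .$$
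The last term is again absorbed by the $L^2$ terms, which proves \eqref{eq.loc1}. For \eqref{eq.loc2}, use in addition $k(|A_j(x-y)|)\leq2^{d+1}k(\dist(fx,fy))$ and the invariance of $m$.
\end{proof}

\begin{lemma}\label{lem.gap}
There is an $\cL$-invariant decomposition $H^{-s}=H'\oplus H''$ into closed subspaces, such that $\dim H'<\infty$ and $\cL$ has spectral radius less than $1$ on $H''$.
\end{lemma}

\begin{proof}
We use the first kernel. Let $\phi$ be smooth and let $\phi_j$ be the density of $\chi_j\phi\,m$ in the coordinates of $2B_j$. Choose $\Xi$ large in terms of $n$. If the $\widehat{\psi_j}$ vanish on $\{|\xi|\leq\Xi\}$, then \eqref{eq.loc1} gives $\|\sum\chi_j\psi_j\|_s^2\leq C_0\sum\int|\xi|^{2s}|\widehat{\psi_j}|^2$. By duality,
\begin{equation}\label{eq.dual}
\sum_j\int_{|\xi|>\Xi}|\xi|^{-2s}|\widehat{\phi_j}|^2\leq C_0\|\phi\|_{-s}^2 .
\end{equation}
Let $\|\psi\|_s\leq1$. Cutting its spectral expansion, write $\psi=\psi'+\psi''$ with $\|\psi'\|_1\leq C$ and $\|\psi''\|_s\leq1$, and with $\|\psi''\|_0$ so small that the right side of \eqref{eq.loc2} for the function $\psi''\circ f$ is at most $C_0$. We have
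$$\langle\phi\circ f^{-1},\psi\rangle=\langle\phi,\psi'\circ f\rangle+\sum_j\big\langle\phi_j,\chi_j\cdot(\psi''\circ f)\big\rangle_{L^2(\R^d)} .$$
The first term, and the frequencies $|\xi|\leq\Xi$ in the sum, contribute at most $C\|\phi\|_{-1}$. Applying the Cauchy--Schwarz inequality and \eqref{eq.loc2} to the other frequencies, we obtain
$$\|\phi\circ f^{-1}\|_{-s}\leq C_0\Big(\sum_j\int_{|\xi|>\Xi}|A_j^{-\mathsf T}\xi|^{-2s}|\widehat{\phi_j}|^2\Big)^{1/2}+C\|\phi\|_{-1}.$$
Integrate with respect to $\mu^n$ and use \eqref{eq.moment} and \eqref{eq.dual}. For $n$ large this gives $\|\cL^n\phi\|_{-s}\leq\frac12\|\phi\|_{-s}+C\|\phi\|_{-1}$. The embedding $H^{-s}\subset H^{-1}$ is compact and $\cL$ is bounded on both spaces. By Hennion's theorem \cite{He}, such an inequality implies that the essential spectral radius of $\cL^n$ on $H^{-s}$ is at most $\frac12$.
\end{proof}

\begin{lemma}\label{lem.erg}
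The only elements of $H^{-s}$ fixed by $\cL$ are the constants.
\end{lemma}

\begin{proof}
The space $L^2$ is dense in $H^{-s}$, so it projects onto $H'$. Since $\cL$ contracts $L^2$, its powers are bounded on $H'$. Hence the Ces\`aro averages of these powers converge on $H^{-s}$ to a finite rank projection $\Pi$ onto the fixed space. On $L^2$, the mean ergodic theorem identifies $\Pi$ with the orthogonal projection onto the fixed functions. As $\Pi(L^2)$ is dense in the finite-dimensional range of $\Pi$, every fixed element lies in $L^2$. By strict convexity of the $L^2$ norm, it is invariant under $\mu$-almost every $f$, and so are its level sets.

It remains to show that an invariant indicator function $\psi$ is constant. For $\phi\in L^2$ we have $|\langle\phi,\psi\rangle|=|\langle\Pi\phi,\psi\rangle|\leq C\|\phi\|_{-s}$, so $\psi\in H^s$. Therefore $\cE(\psi)$ is finite for the second kernel, whatever $R$ is. Put $\Sigma=\sum_j\int a|\widehat{\chi_j\psi}|^2$. Given $\tau\geq1$, by \eqref{eq.moment} we may choose $n$ such that, for each $j$ and $\xi$, the inequality $|A_j^{-\mathsf T}\xi|\geq\tau|\xi|$ has $\mu^n$-probability at least $\frac12$. Lemma \ref{lem.local} then gives
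$$\cE(\psi)\leq C_0\Sigma+C,\qquad\tfrac12\tau^{2s}\Sigma\leq C_0\cE(\psi)+C .$$
With $\tau^{2s}\geq4C_0^2$, this bounds $\cE(\psi)$ independently of $R$. Letting $R\to\infty$ we find
$$\iint\frac{|\psi(x)-\psi(y)|}{\dist(x,y)^{d+1}}\,dm\,dm<\infty .$$
On a connected open subset of $\R^d$, only constant functions have this property \cite{Br}. Since $M$ is connected, $\psi$ is constant.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.main} (using Theorem \ref{thm.inter})]
If $\nu$ has an atom, its atoms of maximal mass form a finite invariant set, and by ergodicity $\nu$ is uniform on a finite orbit. Suppose that $\nu$ has no atom and fix a small $\eps>0$. The set $Y_r=\{x:\nu(B(x,2r))\leq r^{d-\eps}\}$ has measure $1-o(1)$ as $r\to0$, and the function
$$\phi_r=\int_{Y_r}\frac{\mathbf 1_{B(x,r)}}{m(B(x,r))}\,d\nu(x)$$
is bounded by $Cr^{-\eps}$. Let $c>0$ bound $\log\Lip$ on $\supp\mu$ and put $n=\lfloor|\log r|/2c\rfloor$. The elements of $\supp\mu^n$ are $r^{-1/2}$-Lipschitz and $\nu$ is stationary, so $(\cL^n\phi_r)m\to\nu$ weakly. If $\eps$ is small enough, the component of $\cL^n\phi_r$ in $H''$ tends to $0$. Hence its component in $H'$ tends to $\nu$ as a distribution. Since $\dim H'<\infty$, we get $\nu\in H'$, and Lemma \ref{lem.erg} gives $\nu=m$.
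\end{proof}

\section{Tangent measures of stationary probability measures}\label{sec.tangent}

Throughout this section $\mu$ is any probability measure on $\Diff^1(M)$ with finite first moment, and $\nu$ is an ergodic $\mu$-stationary probability measure. We need some notation to state the key result.

On a Euclidean space $V$ of dimension $d$ put $w(u)=(1+|u|)^{-d-2}$. Let $\cM(V)$ be the space of Radon measures $\sigma$ with $\int w\,d\sigma=1$, with the topology of weak convergence of the probability measures $w\sigma$. Invertible affine maps act continuously on it, by pushforward followed by normalization. We write $\sigma-u$ for the translate of $\sigma$ by $-u$. Two subspaces $S_\sigma\subset V_\sigma$ are attached to $\sigma$:
\begin{itemize}
\item $S_\sigma$ is the largest subspace whose translations preserve the Radon measure $\sigma$;
\item $V_\sigma$ is the span of the differences of points of $\supp\sigma$.
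\end{itemize}
The union $\cM(TM)$ of the spaces $\cM(T_xM)$ is a Polish space, through its identification with a closed set of probability measures on $TM$.

Let $\log_xy\in T_xM$ be a Borel choice of a shortest vector whose exponential is $y$. Let $\sigma_{x,t}\in\cM(T_xM)$ be the normalized image of $\nu$ under $y\mapsto e^t\log_xy$. A \emph{tangent law} of $\nu$ is a limit point, as $T\to\infty$, of the law of $\sigma_{x,t}$ when $x$ has law $\nu$ and $t$ is uniform in $[0,T]$. We will see that these laws are tight. We write a tangent law as $\int Q_x\,d\nu(x)$, where $Q_x$ is a probability measure on $\cM(T_xM)$.

Let $(f_n,x_n)_{n\in\Z}$ be the stationary ergodic process in which $x_n=f_n(x_{n-1})$ has law $\nu$, and $f_{n+1}$ has law $\mu$ and is independent of $(f_k,x_k)_{k\leq n}$. For $n\in\Z$, let $g_n$ be the composition which takes $x_0$ to $x_n$. Oseledets' theorem gives numbers $\lambda_1>\cdots>\lambda_p$ and an equivariant random splitting $T_{x_0}M=\bigoplus E_i$ such that, uniformly in $v=\sum v_i$,
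\begin{equation}\label{eq.osel}
|D_{x_0}g_n\,v|^2=e^{o(|n|)}\sum_ie^{2n\lambda_i}|v_i|^2\qquad(n\to\pm\infty).
\end{equation}
The space $E_{\geq i}=\bigoplus_{j\geq i}E_j$ depends only on $x_0$ and $(f_n)_{n\geq1}$, and $E_{\leq i}$ only on $x_0$ and $(f_n)_{n\leq0}$.

\begin{theorem}[Semisimplicity]\label{thm.key}
Let $\int Q_x\,d\nu$ be a tangent law of $\nu$. Given the process $(f_n,x_n)_{n\in\Z}$, draw $\sigma$ with law $Q_{x_0}$.
\begin{enumerate}
\item For $\mu\otimes\nu$-almost every $(f,x)$, the map $D_xf$ sends $Q_x$ to $Q_{fx}$.
\item Almost surely, $\sigma$ is a product of measures on the spaces $E_i$, and each of $S_\sigma$, $V_\sigma$ is the sum of its intersections with the $E_i$.
\item The resulting splitting of $V_\sigma/S_\sigma$ is not random: each space $S_\sigma+(V_\sigma\cap E_i)$ is almost surely a function of $(x_0,\sigma)$.
\item The law $\eta$ of $F_\sigma=S_\sigma+\sum_{\lambda_i<0}(V_\sigma\cap E_i)$ is a stationary measure on $\Gr(TM)$, and
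$$h_\mu(\nu)+\alpha(\eta)\leq0 .$$
If equality holds, then almost surely $V_\sigma\cap E_i=S_\sigma\cap E_i$ whenever $\lambda_i\neq0$.
\end{enumerate}
\end{theorem}

\subsection{Consequences of stationarity on tangent laws}

For a finite measure $\rho$ on $M$ put $\rho_t(x)=\int(1+e^t\dist(x,y))^{-d-2}d\rho(y)$. Thus $\nu_t(x)$ is the constant by which we divide to define $\sigma_{x,t}$.

\begin{lemma}\label{lem.cover}
There is $C=C(M)$ such that for all finite measures $\rho,\omega$ on $M$ and all $t\geq0$,
\begin{equation}\label{eq.cover}
\iint\frac{(1+e^t\dist(x,y))^{-d-1}}{\omega(B(x,e^{-t}))}\,d\rho(y)\,d\omega(x)\leq C\rho(M).
\end{equation}
Moreover, if $\varphi\omega$ is the absolutely continuous part of $\rho$ with respect to $\omega$, then
\begin{equation}\label{eq.density}
|\rho-\varphi(x)\omega|_t(x)\big/\omega_t(x)\longrightarrow0\quad\text{in $\omega$-measure as }t\to\infty .
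\end{equation}
\end{lemma}

\begin{proof}
The ball $B(y,2^ke^{-t})$ is covered by $C2^{kd}$ sets of diameter less than $e^{-t}$. On each of them the $\omega$-integral of $\omega(B(x,e^{-t}))^{-1}$ is at most $1$. Summing over $k$ gives \eqref{eq.cover}.

We have $\omega(B(x,e^{-t}))\leq2^{d+2}\omega_t(x)$, and \eqref{eq.cover} has one power to spare. So the points $y$ outside any fixed neighbourhood of $x$ make a negligible contribution to \eqref{eq.density}. This proves \eqref{eq.density} when $\varphi$ is continuous and the singular part of $\rho$ is carried by a compact $\omega$-null set. Such measures are dense in total variation, and \eqref{eq.cover} controls the error.
\end{proof}

By \eqref{eq.cover} with $\rho=\omega=\nu$, the functions $\int|u|\,w\,d\sigma_{x,t}$ and $\sigma_{x,t}(\{|u|\leq1\})^{-1}$ have bounded $\nu$-integrals. The first bound gives the tightness announced above. Fix a tangent law. Since the marginal on $M$ is always $\nu$, the convergence which defines it also holds against $\varphi(x)G(\sigma)$, for $\varphi\in L^1(\nu)$ and $G$ bounded and continuous on $\cM(TM)$.

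Say that two families of random measures are \emph{asymptotic} if their distance tends to $0$ in probability as $t\to\infty$. We will use two facts.
\begin{itemize}
\item[(a)] On $\{\varphi>0\}$, the magnifications of $\varphi\nu$ and of $\nu$ are asymptotic. This follows from \eqref{eq.density}.
\item[(b)] If $f$ is a $C^1$ diffeomorphism, the magnification of $f_*\nu$ at $fx$ is asymptotic to $D_xf\,\sigma_{x,t}$, and $(f_*\nu)_t(fx)/\nu_t(x)-\int w(D_xf\,u)\,d\sigma_{x,t}(u)\to0$ in probability. Indeed, in the magnified coordinates $f$ converges to $D_xf$ uniformly on compact sets and changes $w$ by a bounded factor, so tightness applies. The same holds for a local chart in place of $f$.
\end{itemize}

For $\sigma\in\cM(V)$, $\xi\in V$ and a positive definite matrix $P$, define a probability measure $\pi$ on $V$ by
$$d\pi(u)=\frac1{Z(\xi,P)}e^{\langle\xi,u\rangle-\frac12\langle Pu,u\rangle}d\sigma(u),\qquad Z(\xi,P)=\int e^{\langle\xi,u\rangle-\frac12\langle Pu,u\rangle}d\sigma(u).$$

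\begin{definition}
A probability measure $Q$ on $\cM(V)$ is \emph{admissible} if:
\begin{itemize}
\item[(A1)] $\sigma(\{|u|\leq1\})^{-1}$ is $Q$-integrable;
\item[(A2)] $Q$ is invariant under the dilations $u\mapsto cu$, $c>0$;
\item[(A3)] for every $P$, if $\sigma$ has law $Q$, if $\xi$ is an independent centred Gaussian vector of covariance $P$, and if $u$ is then drawn with law $\pi$, the pair $(\sigma-u,\xi-Pu)$ has the same law as $(\sigma,\xi)$.
\end{itemize}
\end{definition}

By (A2), condition (A1) holds for balls of any radius. Hence $0\in\supp\sigma$ almost surely, and admissibility is preserved by linear isomorphisms. It is also preserved by conditioning on an event which is invariant under translations and dilations.

\begin{lemma}\label{lem.adm}
The measure $Q_x$ is admissible for $\nu$-almost every $x$.
\end{lemma}

\begin{proof}
Property (A1) passes to the limit by lower semicontinuity, and (A2) comes from the average over $t$. For (A3), facts (a) and (b) allow us to work in a chart, with $\nu$ a probability measure on $\R^d$ and $\sigma_{x,t}$ its normalized image under $y\mapsto e^t(y-x)$. Let $X$ have law $\nu$, put $Y=X+e^{-t}P^{-1}\xi$, and let $X'$ be a conditionally independent copy of $X$ given $Y$. By Bayes' formula, the law of $u=e^t(X'-X)$ given $(X,\xi)$ is the measure $\pi$ attached to $\sigma_{X,t}$. Since $(X',Y)$ and $(X,Y)$ have the same law, so do
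$$(X',\ \sigma_{X,t}-u,\ \xi-Pu)\qquad\text{and}\qquad(X,\ \sigma_{X,t},\ \xi).$$
Now $X'-X\to0$ in probability, and $\pi$ depends continuously on $(\sigma,\xi,P)$. In the limit we get (A3) for almost every $x$ and a countable dense set of $P$, hence for all $P$.
\end{proof}

\begin{lemma}\label{lem.entropy}
Put $c(f,x)=\int\log\big(\int w(D_xf\,u)\,d\sigma(u)\big)\,dQ_x(\sigma)$ and $\bar c=\iint c\,d\mu\,d\nu$. Then $h_\mu(\nu)\leq\bar c<\infty$, and Theorem \ref{thm.key}(1) holds.
\end{lemma}

\begin{proof}
The function $\log\nu_t$ is bounded, so stationarity gives
\begin{equation}\label{eq.stat}
\iint\log\frac{(f_*\nu)_t(fx)}{\nu_t(x)}\,d\nu(x)\,d\mu(f)=\int\Big(\int-\log\frac{\nu_t}{(f_*\nu)_t}\,df_*\nu\Big)d\mu(f).
\end{equation}
The integrand on the left, like $c(f,x)$, has absolute value at most $(d+2)\log\Lip(f)$. By (b), the average of the left side over $t\in[0,T]$ tends to $\bar c$ along the sequence defining the tangent law.

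On the right, apply Lemma \ref{lem.cover} with $\omega=f_*\nu$ and $\rho=\nu$. The ratio $\nu_t/\omega_t$ has $\omega$-integral at most $C$, and it converges in measure to the density $\varphi$ of the absolutely continuous part of $\nu$. So the positive parts of its logarithm are uniformly integrable, and the inner integral is at least $-\log C$. Moreover $\int-\log\varphi\,d\omega$ is the relative entropy of $f_*\nu$ with respect to $\nu$, finite or not. By Fatou's lemma, the lower limit of \eqref{eq.stat} is at least $h_\mu(\nu)$. This proves the inequality.

It follows that $f_*\nu\ll\nu$ for $\mu$-almost every $f$. For such $f$, (a) and (b) show that $\sigma_{fx,t}$ and $D_xf\,\sigma_{x,t}$ are asymptotic when $x$ has law $\nu$. Their averaged laws converge respectively to $\int Q_{fx}\,d\nu(x)$ and $\int(D_xf)_*Q_x\,d\nu(x)$. These measures are thus equal, and (1) follows from the uniqueness of disintegrations.
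\end{proof}

\subsection{Convexity of the entropy}

Let $Q$ be admissible and let $\sigma,\xi$ be as in (A3). Put
$$\Psi_Q(P)=-\E\log Z(\xi,P).$$
Let $\bar u=\nabla_\xi\log Z$ and $K=\nabla_\xi^2\log Z$ be the mean and the covariance matrix of $\pi$. We regard $P$ as a quadratic form. For a linear isomorphism $A$, a change of variables gives
\begin{equation}\label{eq.change}
\Psi_{A_*Q}(P)=\Psi_Q(P\circ A)+\E\log\int w(Au)\,d\sigma(u).
\end{equation}
So a change of Euclidean structure only adds a constant to $\Psi_Q$, and any given form may be taken as the identity matrix $I$.

\begin{proposition}\label{prop.convex}
At $P=I$ we have $\E K^2=\E K$ and $0\leq\E K\leq I$. For every symmetric matrix $B$,
$$\frac d{d\tau}\Big|_{0}\Psi_Q(e^{2\tau B})=\E\tr(BK),\qquad\frac{d^2}{d\tau^2}\Big|_{0}\Psi_Q(e^{2\tau B})=\E\|BK-KB\|_{\mathrm{HS}}^2 .$$
Consequently $\tau\mapsto\Psi_Q(e^{2\tau B})$ is convex, and $|\Psi_Q(P)-\Psi_Q(P')|\leq d\eps$ whenever $e^{-2\eps}P\leq P'\leq e^{2\eps}P$.
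\end{proposition}

\begin{proof}
Let $D=1+|\xi|+|\log\sigma(\{|u|\leq1\})|$, which has moments of all orders by (A1). Locally uniformly in $P$ we have $Z\geq e^{-CD}$. Since $\int w\,d\sigma=1$, we also have $Z\leq Ce^{C|\xi|^2}$, and the $k$-th moment of $\pi$ is at most $C_kD^k$. So all derivatives of $\log Z$ are bounded by polynomials in $D$, which justifies the differentiations below.

Let $\partial_B$ be the derivative with respect to $P$ in the direction $B$, and put $\mathcal D=\partial_B+\frac12\sum B_{ij}\partial_{\xi_i}\partial_{\xi_j}$. As $\xi$ has covariance $P$, the heat equation gives $\partial_B\,\E\,G(\xi,P)=\E\,\mathcal DG$. Clearly $\mathcal DZ=0$. Therefore
$$\mathcal D\log Z=-\tfrac12\langle B\bar u,\bar u\rangle,\qquad\mathcal DK=-KBK-\sum_i(B\bar u)_i\,\partial_{\xi_i}K,$$
where the second identity comes from the first by differentiating twice in $\xi$.

Replacing $(\sigma,\xi)$ by $(\sigma-u,\xi-Pu)$ translates $\pi$ by $-u$. It replaces $\bar u$ by $\bar u-u$ and leaves the central moments $K$ and $\partial_{\xi_i}K$ unchanged. Hence (A3) gives
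$$\E[\bar u\otimes\bar u]=\E[(\bar u-u)\otimes(\bar u-u)]=\E K,\qquad\E[\bar u\otimes\partial_{\xi_i}K]=\E[(\bar u-u)\otimes\partial_{\xi_i}K]=0 .$$
We conclude that
\begin{equation}\label{eq.deriv}
\partial_B\Psi_Q=\tfrac12\E\tr(BK),\qquad\partial_B\,\E K=-\E[KBK].
\end{equation}
By (A2), $\E K$ is homogeneous of degree $-1$ in $P$. Taking $B=P=I$ in \eqref{eq.deriv}, we get $\E K^2=\E K$. Since $(\E K)^2\leq\E K^2$, this implies $\E K\leq I$.

The curve $e^{2\tau B}$ has velocity $2B$ and acceleration $4B^2$ at $\tau=0$. By \eqref{eq.deriv} the first derivative is as stated, and the second one equals
$$2\E\tr(B^2K)-2\E\tr(BKBK)=2\E\tr(B^2K^2-BKBK)=\E\|BK-KB\|^2_{\mathrm{HS}} .$$
The last assertions follow by applying these formulas at every point of the curve.
\end{proof}

\subsection{Product decompositions of tangent measures}

We keep an admissible measure $Q$. The functions of $\sigma$ used in this subsection are universally measurable.

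\begin{lemma}\label{lem.gauss}
For $Q$-almost every $\sigma$ the following holds: if $\partial_v\sigma=\ell\sigma$ in the sense of distributions, where $v\in V$ and $\ell$ is an affine function, then $v\in S_\sigma$.
\end{lemma}

\begin{proof}
The vectors $v$ for which some $\ell$ exists form a subspace. The affine span of $\supp\sigma$ is $V_\sigma$, so $v$ determines the restriction of $\ell$ to $V_\sigma$. Write it as $\beta_0(v)+\beta_1(v,\cdot)$, with $\beta_0$ linear and $\beta_1$ bilinear. Dilating $\sigma$ by $c$ divides $\|\beta_0\|$ by $c$ and $\|\beta_1\|$ by $c^2$. By (A2), both of these finite random variables vanish almost surely.
\end{proof}

\begin{lemma}\label{lem.strict}
Take $P=I$ and put $\widehat K=\E[K\mid S_\sigma,V_\sigma]$. Almost surely, $\widehat K$ is the identity on $S_\sigma$, vanishes on $V_\sigma^\perp$, and has all its eigenvalues in $(0,1)$ on $V_\sigma\cap S_\sigma^\perp$.
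\end{lemma}

\begin{proof}
The measure $\pi$ is the product of a Gaussian measure of covariance $I$ on $S_\sigma$ and a measure on $S_\sigma^\perp$, and the affine span of its support is $V_\sigma$. So only the upper bound on the eigenvalues needs proof. The spaces $S_\sigma,V_\sigma$ are unchanged by translations and dilations of $\sigma$. Applying Proposition \ref{prop.convex} after conditioning on events defined by them, we get $\E[K^2\mid S_\sigma,V_\sigma]=\widehat K$ and $\widehat K\leq I$.

Let $q$ be the orthogonal projection onto $\ker(\widehat K-I)$. Then
$$\E\|(K-I)q\|^2_{\mathrm{HS}}=\E\tr\big(q(I-\widehat K)q\big)=0.$$
So almost surely each $v$ in the image of $q$ satisfies $Kv=v$ for all $\xi$. This means that $\partial_vZ=(\langle\xi,v\rangle+b)Z$ for a constant $b$. Integrating by parts,
$$\int e^{\langle\xi,u\rangle-|u|^2/2}\,d(\partial_v\sigma)=\partial_vZ-\langle\xi,v\rangle Z=bZ .$$
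By uniqueness of the Laplace transform $\partial_v\sigma=b\sigma$, and Lemma \ref{lem.gauss} gives $v\in S_\sigma$.
\end{proof}

\begin{lemma}\label{lem.count}
Let $\sigma$ satisfy the conclusion of Lemma \ref{lem.gauss}. Consider all decompositions $V=E\oplus E'$ along which $\sigma$ is a product measure. For each of them, $S_\sigma$ and $V_\sigma$ are the sums of their intersections with $E$ and $E'$. Moreover, only countably many subspaces $S_\sigma+(V_\sigma\cap E)$ arise in this way.
\end{lemma}

\begin{proof}
The first assertion is clear for $V_\sigma$. Let $v+v'\in S_\sigma$ with $v\in E$ and $v'\in E'$. The translations along $v$ multiply the factor of $\sigma$ on $E$ by constants. So $\partial_v\sigma$ is a multiple of $\sigma$, and $v\in S_\sigma$.

Let $G$ be the group of those $R\in\GL(V)$ for which the map
$$(u,u')\longmapsto\Big(\frac{u+u'}2+R\,\frac{u-u'}2,\ \frac{u+u'}2-R\,\frac{u-u'}2\Big)$$
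preserves the Radon measure $\sigma\otimes\sigma$. It is closed, hence a Lie group with countably many components. Let $X$ be in its Lie algebra. For $\phi,\chi\in C_c^\infty(V)$, differentiation gives
$$\iint\big\langle\chi(u')\nabla\phi(u)-\phi(u)\nabla\chi(u'),\,X(u-u')\big\rangle\,d\sigma(u)\,d\sigma(u')=0 .$$
Suppose $\int\chi\,d\sigma=1$ and put $u_\chi=\int u'\chi(u')\,d\sigma(u')$. Integration in $u'$ yields
$$\int\langle\nabla\phi(u),Xu-Xu_\chi\rangle\,d\sigma(u)=\int\phi\,\ell_\chi\,d\sigma,$$
where $\ell_\chi$ is an affine function independent of $\phi$. Subtract these identities for two choices $\chi,\chi'$. We find that $\partial_v\sigma$ is an affine function times $\sigma$ for $v=X(u_\chi-u_{\chi'})$, so that $v\in S_\sigma$. The vectors $u_\chi-u_{\chi'}$ span $V_\sigma$, and thus $XV_\sigma\subset S_\sigma$. So the identity component $G^\circ$ preserves $V_\sigma$ and $S_\sigma$, and acts trivially on $V_\sigma/S_\sigma$.

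Now let $\sigma$ be a product along $E\oplus E'$, and let $R$ be $-1$ on $E$ and $1$ on $E'$. The map above exchanges the $E$-components of $u$ and $u'$, so $R\in G$. The action of $R$ on $V_\sigma/S_\sigma$ depends only on the coset $RG^\circ$, and its $(-1)$-eigenspace is the image of $V_\sigma\cap E$.
\end{proof}

\subsection{Proof of Theorem \ref{thm.key}}

Part (1) was proved in Lemma \ref{lem.entropy}. The rest takes three steps.

\medskip
(i) \emph{Product structure.} Write $\Psi_x=\Psi_{Q_x}$, let $I_x$ be the Riemannian form on $T_xM$, and put $b(x)=\Psi_x(I_x)$. The bounds on $Z$ in the proof of Proposition \ref{prop.convex}, together with \eqref{eq.cover}, show that $b\in L^1(\nu)$. By (1) and \eqref{eq.change},
$$\Psi_{x_0}(I_{x_n}\circ D_{x_0}g_n)=b(x_n)-\sum_{k=0}^{n-1}c(f_{k+1},x_k)\qquad(n\in\Z),$$
where the sum stands for $-\sum_{k=n}^{-1}$ if $n<0$. By the ergodic theorem the right side is $-n\bar c+o(|n|)$ as $n\to\pm\infty$.

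Consider the forms $P_\tau(v)=\sum e^{2\tau\lambda_i}|v_i|^2$. By \eqref{eq.osel} and the Lipschitz bound of Proposition \ref{prop.convex}, we have $\Psi_{x_0}(P_n)=-n\bar c+o(|n|)$. Take $P_0$ as the Euclidean structure. Then the $E_i$ are orthogonal and $P_\tau=e^{2\tau B}$, where $B$ acts on $E_i$ by $\lambda_i$. The convex function $\tau\mapsto\Psi_{x_0}(P_\tau)$ has slope $-\bar c$ at both ends, so it is affine. Hence, for almost every trajectory,
\begin{equation}\label{eq.flat}
\E\tr(BK)=-\bar c\qquad\text{and}\qquad BK=KB\ \text{ almost surely},
\end{equation}
the remaining randomness being that of $(\sigma,\xi)$.

By continuity in $\xi$, for almost every $\sigma$ the Hessian of $\log Z(\cdot,P_0)$ is everywhere block diagonal. So $Z(\cdot,P_0)$ is a product of functions on the spaces $E_i$. It is the Laplace transform of $e^{-P_0/2}\sigma$, which is therefore a product measure, and so is $\sigma$. With Lemma \ref{lem.count}, this proves (2).

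\medskip
(ii) \emph{The splitting is not random.} Put $z_n=(x_n,D_{x_0}g_n\,\sigma)$. By (1) the process $(f_n,z_n)$ is stationary, and $(f_k)_{k>n}$ is independent of $(f_k,z_k)_{k\leq n}$. Fix $i$ and let $F^+=S_\sigma+(V_\sigma\cap E_{\geq i})$. By (2) and Lemma \ref{lem.count}, the conditional law of $F^+$ given $z_0$ is purely atomic. Let $\kappa(z_0)$ be the mass of its largest atom.

The space $F^+$ is equivariant and is a function of $z_0,f_1,f_2,\ldots$ So its conditional law given $z_0,f_1,\ldots,f_n$ is a linear image of the corresponding law at $z_n$, and its largest atom has mass $\kappa(z_n)$. L\'evy's zero-one law, applied to each of the countably many values of $F^+$, shows that $\kappa(z_n)\to1$ almost surely. By stationarity $\kappa(z_0)=1$. Thus $F^+$ is a function of $z_0$.

The same argument applies to $F^-=S_\sigma+(V_\sigma\cap E_{\leq i})$. Conditioning on $z_0,f_0,\ldots,f_{-n+1}$ is the same as conditioning on $z_{-n},f_{-n+1},\ldots,f_0$, and these maps are independent of the process up to time $-n$. Since $S_\sigma+(V_\sigma\cap E_i)=F^+\cap F^-$, we obtain (3).

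\medskip
(iii) \emph{The entropy inequality.} By (3), $F_\sigma$ is an equivariant function of $z_0$, so its law $\eta$ is stationary. By (2), \eqref{eq.osel} and the ergodic theorem,
\begin{equation}\label{eq.alpha}
\alpha(\eta)=\E\sum_i\lambda_i\dim(F_\sigma\cap E_i).
\end{equation}
Given the trajectory, keep the Euclidean structure $P_0$ and let $\gamma_i$ be the trace on $E_i$ of the matrix $\widehat K$ of Lemma \ref{lem.strict}. That lemma and (2) give
$$\dim(S_\sigma\cap E_i)\leq\gamma_i\leq\dim(V_\sigma\cap E_i),$$
and both inequalities are strict unless the two dimensions agree. Now $F_\sigma\cap E_i$ equals $V_\sigma\cap E_i$ if $\lambda_i<0$, and $S_\sigma\cap E_i$ otherwise. So Lemma \ref{lem.entropy}, \eqref{eq.flat} and \eqref{eq.alpha} yield
$$-h_\mu(\nu)\geq-\bar c=\E\sum_i\lambda_i\gamma_i\geq\alpha(\eta),$$
with the stated condition for equality. \qed

\section{Proof of the main statements}\label{sec.last}

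\subsection{Proof of Theorem \ref{thm.main}}

By \S\ref{sec.red}, what remains is Theorem \ref{thm.inter}. Let $\mu$ be as in Theorem \ref{thm.main} and let $\nu$ be ergodic and stationary. Note that $\lambda_1>0$, by \eqref{eq.UE} applied to lines.

\begin{lemma}\label{lem.dicho}
The measure $\nu$ is $\Gamma_\mu$-invariant. Under every tangent law, $\sigma$ is almost surely either $\delta_0$ or the Lebesgue measure.
\end{lemma}

\begin{proof}
Let $\eta$ be as in Theorem \ref{thm.key}. Its restriction to the subspaces of a given dimension is stationary. Dimensions $0$ and $d$ contribute zero to $\alpha(\eta)$, because the volume is preserved. Any other dimension charged by $\eta$ makes a positive contribution. Hence $h_\mu(\nu)=\alpha(\eta)=0$, and $F_\sigma$ is $\{0\}$ or $T_{x_0}M$. In particular $\nu$ is invariant, and we are in the equality case, so that $F_\sigma=S_\sigma$.

If $S_\sigma=T_{x_0}M$, then $\sigma$ is the Lebesgue measure. If $S_\sigma=\{0\}$, the equality case shows that all exponents on $V_\sigma$ are zero; in particular $V_\sigma$ is proper. Suppose the invariant event $\{S_\sigma=\{0\}\neq V_\sigma\}$ had positive probability. The conditional law of $V_\sigma$ on this event would be stationary, carried by proper non-zero subspaces, and of cocycle average zero. This contradicts \eqref{eq.UE}.
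\end{proof}

Suppose from now on that $\nu$ has no atom. We must exclude that it looks like a Dirac mass at a positive proportion of scales. We start with the Margulis function argument of \cite{EM,Ch}. By \eqref{eq.moment} for lines, there is $n$ such that
$$\int\dist(fx,fy)^{-2s}d\mu^n(f)\leq\tfrac12\dist(x,y)^{-2s}+C\qquad(x\neq y).$$
Iterating, $\limsup_k\int\dist(fx,fy)^{-2s}d\mu^{nk}(f)\leq2C$. The measure $\nu\otimes\nu$ is invariant and does not charge the diagonal. Applying this to truncations of $\dist^{-2s}$, we get $\iint\dist^{-2s}d\nu\,d\nu\leq2C$. It follows that
\begin{equation}\label{eq.frostman}
\nu(B(x,r))\leq Cr^s\qquad(x\in M,\ r>0).
\end{equation}

We now let $T\to\infty$. By Lemma \ref{lem.dicho} and tightness, there is $\eps_T\to0$ with the following property. Let $\cF$ be the set of $(x,t)\in M\times\R$ such that $\sigma_{x,t}$ is $\eps_T$-close to the Lebesgue measure, for the Prokhorov distance between the measures $w\sigma$. Define $\cP$ in the same way with $\delta_0$. Then
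\begin{equation}\label{eq.most}
(\nu\otimes dt)\big((M\times[0,T])\setminus(\cF\cup\cP)\big)=o(T).
\end{equation}
Put $\cF_x=\{t:(x,t)\in\cF\}$. The non-negative function
$$\Delta(x,t)=\log\frac{\nu(B(x,e^{-t}))}{\nu(B(x,e^{-t-1}))}$$
equals $d+o(1)$ on $\cF$ and $o(1)$ on $\cP$, and $\int e^{\Delta}d\nu\leq C$ by \eqref{eq.cover}. Integrating it in $t$, we get for $0\leq T'\leq T$
\begin{equation}\label{eq.count}
-\log\nu(B(x,e^{-T'}))=d\,|\cF_x\cap[0,T']|+o(T)\qquad\text{in }L^1(\nu).
\end{equation}
Let $C_1$ be a bound for $2\log\Lip$ on $\supp\mu$.

\begin{lemma}\label{lem.transport}
Given $\eps>0$, there is $c>0$ such that the following holds uniformly for $t\in[\eps T,T]$, $n\leq cT$, and $g$ with $g$ or $g^{-1}$ in $\supp\mu^n$. Let $Y$ be the set of $x$ such that $(gx,t')\in\cP$ for some $t'$ within $C_1$ of $t-\log\|D_xg\|$. Then
$$\nu\{x\in Y:(x,t)\in\cF\}=o(1).$$
\end{lemma}

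\begin{proof}
Let $r=e^{-t}$, $x\in Y$ and $r'=r\|D_xg\|$; note that $r'\geq r$. The $C^{1+\theta}$ norm of $g$ is at most $C^{n+1}$. So if $c$ is small, every $y=\exp_xu$ in $B(x,r)$ satisfies
$$\|D_yg\|=(1+o(1))\|D_xg\|,\qquad\dist(gx,gy)=|D_xg\,u|+o(r').$$
Suppose that also $y\in Y$. By the definition of $\cP$, there is $\delta=o(1)$ such that $B(gx,\delta r')$ carries more than two thirds of the mass of $B(gx,3r')$, and likewise at $gy$. Each of the two small balls lies in both large ones. If they were disjoint, each would have less mass than the other. Hence $\dist(gx,gy)=o(r')$, and $|D_xg\,u|=o(r\|D_xg\|)$.

Thus $Y\cap B(x,r)$ lies within $o(r)$ of the hyperplane orthogonal to a most expanded direction of $D_xg$. If moreover $(x,t)\in\cF$, it follows that $\nu(Y\cap B(x,r))=o(\nu(B(x,r)))$, uniformly in $x$. On the other hand, \eqref{eq.cover} with $\rho=\nu$ and $\omega=\nu|_Y$ gives
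$$\int_Y\frac{\nu(B(x,r))}{\nu(Y\cap B(x,r))}\,d\nu(x)\leq C .$$
The lemma follows from Markov's inequality.
\end{proof}

Put $\beta=s/2d$ and fix $\eps\in(0,\beta/4)$. Take $c$ as in Lemma \ref{lem.transport}, with $cC_1\leq\eps$. For $n\leq cT$ and $g\in\supp\mu^n$, set
$$\kappa_g(x)=\log\|D_xg\|+\log\|(D_xg)^{-1}\| .$$
Since $\nu$ is invariant, the map $(x,t)\mapsto(gx,t-\log\|D_xg\|)$ preserves $\nu\otimes dt$. Apply Lemma \ref{lem.transport} to $g$, then \eqref{eq.most}, then Lemma \ref{lem.transport} to $g^{-1}$. Outside a subset of $M\times[2\eps T,T]$ whose measure is $o(T)$ uniformly in $g$, we obtain
\begin{equation}\label{eq.spread}
\begin{aligned}
(x,t)\in\cF&\ \Longrightarrow\ (gx,\,t-\log\|D_xg\|)\in\cF\\
&\ \Longrightarrow\ (x,t-\tau)\notin\cP\ \text{ whenever }|\tau-\kappa_g(x)|\leq C_1 .
\end{aligned}
\end{equation}
Along the random walk, $\kappa_{g_n}(x)$ starts at $0$, has increments at most $C_1$, and grows with speed $\lambda_1-\lambda_p>0$. So for some $c'>0$, with probability $1-o(1)$ in $x$ and the walk, every $\tau\in[0,c'T]$ is within $C_1$ of some $\kappa_{g_n}(x)$ with $n\leq cT$. Summing the exceptional sets of \eqref{eq.spread} over $n$ and averaging over the walk, we find that
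\begin{equation}\label{eq.triples}
\big\{(x,t,\tau)\in M\times[2\eps T,T]\times[0,c'T]:\ (x,t)\in\cF,\ (x,t-\tau)\in\cP\big\}
\end{equation}
has measure $o(T^2)$.

Cut $[2\eps T,T]$ into a fixed number of consecutive intervals $J_1,J_2,\ldots$ of equal length at most $\min\{\eps,c'/2\}\,T$. Put $e_j(x)=|\cF_x\cap J_j|/|J_j|$. By \eqref{eq.most} and \eqref{eq.triples},
$$e_{j+1}(1-e_j)\to0\quad\text{in $\nu$-probability, for every }j.$$
By \eqref{eq.frostman} and \eqref{eq.count}, we have $|\cF_x\cap[0,T]|\geq(2\beta-o(1))T$ with probability $1-o(1)$. For such $x$, some $J_j$ which meets $[\beta T,T]$ has $e_j\geq\beta/2$. Outside a set of measure $o(1)$, this forces $e_{j-1}=1-o(1)$, and by induction $e_i=1-o(1)$ for all $i<j$. These intervals $J_i$ cover $[2\eps T,(\beta-\eps)T]$. Therefore
$$|\cF_x\cap[0,\beta T]|\geq(\beta-3\eps-o(1))T$$
with probability $1-o(1)$. As $\eps$ is arbitrary, \eqref{eq.count} shows that $-\log\nu(B(x,e^{-\beta T}))/\beta T\to d$ in probability. This proves Theorem \ref{thm.inter}, and with it Theorem \ref{thm.main}. \qed

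\subsection{Proof of Theorem \ref{thm.inv}}

We convert the random subspace $F_\sigma$ of Theorem \ref{thm.key} into subbundles over $M$, by a construction of Harder--Narasimhan type. For a subspace $W$ of $T_xM$ put
$$r_x(W)=\int\dim(F_\sigma\cap W)\,dQ_x(\sigma).$$
This function is equivariant and upper semicontinuous in $W$, and it satisfies
$$r_x(W+W')+r_x(W\cap W')\geq r_x(W)+r_x(W').$$
So for $t\in[0,1]$ the maximizers of $r_x(W)-t\dim W$ exist and are closed under sums. Let $F_t(x)$ be the largest one. By ergodicity, the maximum of $r_x$ on the subspaces of a given dimension is almost everywhere constant. Hence, over a Borel set of full measure independent of $t$, the field $F_t$ has a Borel graph. It is therefore an invariant subbundle.

Like every invariant subbundle, $F_t$ is the sum of its intersections with the Oseledets spaces. The same is true of $F_\sigma$, so $r_{x_0}(\bigoplus W_i)=\sum r_{x_0}(W_i)$ for all $W_i\subset E_i$. Thus $F_t\cap E_i$ attains the maximum in
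$$\phi_i(t)=\max_{W\subset E_i}\big(r_{x_0}(W)-t\dim W\big).$$
The function $\phi_i$ is piecewise affine with slope $-\dim(F_t\cap E_i)$. Also $\phi_i(0)=r_{x_0}(E_i)$ and $\phi_i(1)=0$. So $r_{x_0}(E_i)=\int_0^1\dim(F_t\cap E_i)\,dt$. With \eqref{eq.alpha} and Theorem \ref{thm.key}(4), this gives
$$\int_0^1\alpha(F_t)\,dt=\alpha(\eta)\leq-h_\mu(\nu),$$
and one of the subbundles $F_t$ has the required property. \qed

\subsection{Proof of Corollary \ref{cor.orbits}}

The deduction follows \cite{BQ1,Ch}, and we use the drift argument of \cite{BdS}. Let $O$ be a non-empty finite invariant set and $\phi=-\log\dist(\cdot,O)$. The complement of $O$ is invariant, and on it each element of $\supp\mu^N$ changes $\phi$ by at most a constant $C$. By \eqref{eq.UE} for lines, there are $c>0$ and $R_0$ such that
\begin{equation}\label{eq.drift}
\int\phi(fy)\,d\mu^N(f)\leq\phi(y)-c\qquad\text{whenever }R_0\leq\phi(y)<\infty .
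\end{equation}
So the orbit of a point $y\notin O$ has at least $(\phi(y)-R_0)/C$ elements. If there were infinitely many orbits with at most $k$ elements, a sequence of them would converge to a finite invariant set, contradicting this bound. Hence the finite orbits are countable.

Let $x_0$ have an infinite orbit. By Breiman's law of large numbers \cite{Bre}, almost surely every limit point $\omega$ of $\frac1n\sum_{k<n}\delta_{x_k}$ is stationary. In view of Theorem \ref{thm.main}, it suffices to show for each $O$ that almost surely all these limits satisfy $\omega(O)=0$.

For an integer $R\geq R_0$, put $\phi_R=\max\{\phi-R,0\}$ and $\psi_R(y)=\int\phi_R(fy)\,d\mu^N(f)-\phi_R(y)$. By \eqref{eq.drift},
$$\psi_R\leq-c\,\mathbf 1_{\{\phi>R+C\}}+C\,\mathbf 1_{\{|\phi-R|\leq C\}}\qquad\text{on }M\setminus O.$$
Apply the law of large numbers for bounded martingale differences along each residue class modulo $N$. Since $\phi_R\geq0$, it gives $\liminf\frac1n\sum_{k<n}\psi_R(x_k)\geq0$ almost surely. Consequently $c\,\omega(O)\leq C\,\omega\{|\phi-R|\leq C\}$, and the right side tends to $0$ as $R\to\infty$. \qed

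\begin{thebibliography}{99}

\bibitem{AS1} R. Aoun and C. Sert, \emph{Stationary probability measures on projective spaces for block-Lyapunov dominated systems}, Math. Ann. 388 (2024).

\bibitem{AS2} R. Aoun and C. Sert, \emph{Stationary probability measures on projective spaces 2: the critical case}, arXiv preprint (2023).

\bibitem{AV} A. Avila and M. Viana, \emph{Extremal Lyapunov exponents: an invariance principle and applications}, Invent. Math. 181 (2010).

\bibitem{BPS} L. Barreira, Ya. Pesin and J. Schmeling, \emph{Dimension and product structure of hyperbolic measures}, Ann. of Math. 149 (1999).

\bibitem{BH} T. B\'enard and W. He, \emph{Effective equidistribution of random walks on simple homogeneous spaces}, arXiv:2511.13512.

\bibitem{BdS} T. B\'enard and N. de Saxc\'e, \emph{Random walks with bounded first moment on finite-volume spaces}, Geom. Funct. Anal. 32 (2022).

\bibitem{BZ} T. B\'enard and Z. Zhang, \emph{Rigidity and equidistribution of random walks by diffeomorphisms near the conservative regime}, arXiv:2605.27008.

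\bibitem{BQ1} Y. Benoist and J.-F. Quint, \emph{Mesures stationnaires et ferm\'es invariants des espaces homog\`enes}, Ann. of Math. 174 (2011).

\bibitem{BQproj} Y. Benoist and J.-F. Quint, \emph{Random walks on projective spaces}, Compos. Math. 150 (2014).

\bibitem{BFLM} J. Bourgain, A. Furman, E. Lindenstrauss and S. Mozes, \emph{Stationary measures and equidistribution for orbits of nonabelian semigroups on the torus}, J. Amer. Math. Soc. 24 (2011).

\bibitem{Bre} L. Breiman, \emph{The strong law of large numbers for a class of Markov chains}, Ann. Math. Statist. 31 (1960).

\bibitem{Br} H. Brezis, \emph{How to recognize constant functions. Connections with Sobolev spaces}, Russian Math. Surveys 57 (2002).

\bibitem{BEFR} A. Brown, A. Eskin, S. Filip and F. Rodriguez Hertz, \emph{Measure rigidity for generalized u-Gibbs states and stationary measures via the factorization method}, arXiv preprint (2025).

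\bibitem{BRH} A. Brown and F. Rodriguez Hertz, \emph{Measure rigidity for random dynamics on surfaces and related skew products}, J. Amer. Math. Soc. 30 (2017).

\bibitem{BRH2} A. Brown and F. Rodriguez Hertz, \emph{Entropy formula for Furstenberg entropy: invariance principle and exact dimensionality of contracting stationary measures}, arXiv:2611.41798.

\bibitem{Ch} P. N. Chung, \emph{Stationary measures and orbit closures of uniformly expanding random dynamical systems on surfaces}, arXiv:2006.03166.

\bibitem{Cr} H. Crauel, \emph{Extremal exponents of random dynamical systems do not vanish}, J. Dynam. Differential Equations 2 (1990).

\bibitem{DD} J. DeWitt and D. Dolgopyat, \emph{Conservative coexpanding on average diffeomorphisms}, arXiv preprint (2025).

\bibitem{DDZ} J. DeWitt, D. Dolgopyat and Z. Zhang, \emph{Ergodicity of (co)expanding on average random dynamical systems}, preprint (2026).

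\bibitem{EM} A. Eskin and G. Margulis, \emph{Recurrence properties of random walks on finite volume homogeneous manifolds}, in Random Walks and Geometry, de Gruyter (2004).

\bibitem{Fu} H. Furstenberg, \emph{Noncommuting random products}, Trans. Amer. Math. Soc. 108 (1963).

\bibitem{FK} H. Furstenberg and Y. Kifer, \emph{Random matrix products and measures on projective spaces}, Israel J. Math. 46 (1983).

\bibitem{GR} Y. Guivarc'h and A. Raugi, \emph{Actions of large semigroups and random walks on isometric extensions of boundaries}, Ann. Sci. \'Ec. Norm. Sup\'er. 40 (2007).

\bibitem{GSV} D. Guo, S. Shamai and S. Verd\'u, \emph{Mutual information and minimum mean-square error in Gaussian channels}, IEEE Trans. Inform. Theory 51 (2005).

\bibitem{He} H. Hennion, \emph{Sur un th\'eor\`eme spectral et son application aux noyaux lipchitziens}, Proc. Amer. Math. Soc. 118 (1993).

\bibitem{Ho1} M. Hochman, \emph{Dynamics on fractals and fractal distributions}, arXiv:1008.3731.

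\bibitem{Ho2} M. Hochman, \emph{Geometric rigidity of $\times m$ invariant measures}, J. Eur. Math. Soc. 14 (2012).

\bibitem{Le} F. Ledrappier, \emph{Positivity of the exponent for stationary sequences of matrices}, in Lyapunov Exponents, Lecture Notes in Math. 1186 (1986).

\bibitem{MP} P. M\"orters and D. Preiss, \emph{Tangent measure distributions of fractal measures}, Math. Ann. 312 (1998).

\bibitem{PP} M. Payar\'o and D. Palomar, \emph{Hessian and concavity of mutual information, differential entropy, and entropy power in linear vector Gaussian channels}, IEEE Trans. Inform. Theory 55 (2009).

\bibitem{Wu} M. Wu, \emph{Projection theorems with countably many exceptions and applications to the exact overlaps conjecture}, arXiv preprint (2025).

\bibitem{AC} \emph{Absolute continuity of invariant measures for random diffeomorphisms}, arXiv:2610.22654, as cited in \cite{BZ}.

\end{thebibliography}

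\end{document}
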